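\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\def\CC{{\mathbf C}}
\def\ZZ{{\mathbf Z}}
\def\PP{{\mathbf P}}
\def\O{{\mathcal O}}
\def\I{{\mathcal I}}
\def\N{{\mathcal N}}
\def\Pic{\operatorname{Pic}}
\def\Sym{\operatorname{Sym}}

\begin{document}

\title{Smooth Curves on Quintic Threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine all pairs $(d,g)$ that occur as the degree and genus of a smooth connected curve on a general quintic threefold in $\PP^4$. With five exceptions, they are the pairs for which $d^2+5d+10-10g$ is $0$, $16$, $24$ or at least $30$. No other pair occurs on any smooth quintic threefold. When $g\geq d-2$ the curves constructed lie on smooth hyperplane sections. When $g\leq d-3$ they are infinitesimally rigid.
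\end{abstract}

\maketitle

\section{Introduction}

Halphen's problem asks for the degrees $d$ and genera $g$ of the smooth curves in a given projective variety. L.~Gruson and C.~Peskine \cite{GP} solved it for $\PP^3$. S.~Mori \cite{Mo} found the pairs that occur on smooth quartic surfaces, and A.~L.~Knutsen \cite{Kn1} did the same for $K3$ surfaces of every degree.

One motivation for \cite{Kn1} was to produce curves on Calabi-Yau threefolds. Following H.~Clemens \cite{Cl} and S.~Katz \cite{Ka}, one places the $K3$ surface in a nodal threefold and then deforms. In this way, building on work of H.~P.~Kley, Knutsen \cite{Kn2} found smooth isolated curves of genus $g\leq 22$ on the general quintic threefold, and X.~Yu \cite{Yu} added finitely many pairs with $g\leq 29$. For arbitrary $g$ and $d\gg 0$, A.~Zahariuc \cite{Za} constructed rigid stable maps with smooth source. In the opposite direction, Z.~Liu and Y.~Ruan \cite{LR} proved that every curve on a smooth quintic threefold satisfies $\Delta\geq 0$, where
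\[ \Delta=\Delta(d,g):=d^2+5d+10-10g. \]
For curves in $\PP^3$, gaps just below the maximal genus were studied in \cite{Do} and \cite{El}.

We solve Halphen's problem for the quintic threefold.

\begin{thm}\label{main}
Let $d>0$ and $g\geq 0$ be integers. A general quintic threefold $X\subset\PP^4$ contains a smooth connected curve $C$ of degree $d$ and genus $g$ if and only if
\begin{itemize}
\item[(i)] $\Delta\in\{0,16,24\}$ and $(d,g)\neq(6,6),(7,7),(11,17)$, or
\item[(ii)] $\Delta\geq 30$ and $(d,g)\neq(5,3),(10,13)$.
\end{itemize}
If neither condition holds, then no smooth quintic threefold contains such a curve.

Moreover, $C$ can be chosen on a smooth hyperplane section of $X$ if $g\geq d-2$, and with $H^0(\N_{C/X})=0$ if $g\leq d-3$.
\end{thm}

Here ``general'' refers to a Zariski open set depending on $(d,g)$. Thus one very general quintic realizes the whole list, whereas in \cite{Mo} and \cite{Kn1} the surface has to be chosen according to the pair. Every pair with $g\leq d-3$ satisfies (ii), so we obtain:

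\begin{cor}
For all $g\geq 0$ and $d\geq g+3$, a general quintic threefold contains a smooth infinitesimally rigid curve of degree $d$ and genus $g$.
\end{cor}

Section \ref{small} proves necessity and treats case (i). The main construction starts from the curves of Mori and Knutsen on quartic surfaces. In Section \ref{quartic} we show that they cut out general line bundles on general plane quartics. In Section \ref{high} this lets us glue them to plane curves and smooth the union on a quintic surface. The degeneration of surfaces is the one used in \cite{GH}, and the search for curves on a Calabi-Yau threefold through Noether-Lefschetz loci of hyperplane sections goes back to C.~Voisin \cite{Vo1}. In Section \ref{low} we reach the low genera by attaching a rational curve that lies, as in \cite{Cl}, on a $K3$ surface in a singular quintic.

The ground field is $\CC$.

\section{Preliminaries}\label{pre}

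A \emph{smooth curve} is connected, while a smooth divisor need not be. The \emph{type} of a curve is the pair formed by its degree and its arithmetic genus. We write $H$ for the hyperplane class, $V_k$ for the space of forms of degree $k$ in $x_0,\dots,x_3$, and $P\subset\PP^3$ for the plane $x_3=0$.

We use the following known results.

\begin{thm}[\cite{Mo}, {\cite[Thm.~1.1]{Kn1}}]\label{mori}
If $e>0$, $0\leq h<e^2/8$ and $(e,h)\neq(5,3)$, there is a smooth quartic surface $S$ with a smooth curve $B$ of type $(e,h)$ such that $\Pic S=\ZZ H\oplus\ZZ B$.
\end{thm}

\begin{prop}\label{space}
{\rm (a) \cite{Ha}} A locally Cohen-Macaulay curve of degree $e$ in $\PP^3$ has arithmetic genus at most $(e-1)(e-2)/2$, and at most $(e-2)(e-3)/2$ if it is not planar.

{\rm (b) \cite{GP}} If a smooth nonplanar curve of type $(d,g)$ in $\PP^3$ has $g>d(d-3)/6+1$, then it lies on a quadric and $g=(a-1)(b-1)$ for positive integers with $a+b=d$.
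\end{prop}

The theorem of Gordan and Noether \cite{GN} (see also \cite{BFP}) says that a form in at most four variables with identically vanishing Hessian is a cone. Applied to $y\mapsto\theta(y^k)$, it gives:

\begin{prop}\label{hess}
Let $\dim W\leq 4$ and $k\geq 2$, and let $\theta$ be a linear form on $\Sym^kW$ with $\theta(a\Sym^{k-1}W)\neq0$ for all nonzero $a\in W$. Then the bilinear form $(a,a')\mapsto\theta(y^{k-2}aa')$ is nondegenerate for general $y\in W$.
\end{prop}

Let $C$ be a regularly embedded curve, with normal bundle $\N$, in a fibre of a flat projective family over a smooth base $T$. Let $\kappa$ be the obstruction map from the tangent space of $T$ to $H^1(\N)$. Near $C$, the relative Hilbert scheme is the zero scheme of a holomorphic map germ $H^0(\N)\times T\to H^1(\N)$ with derivative $(0,\kappa)$; see \cite[I.2]{Ko}. This yields:

\begin{lemma}\label{hilb}
If $T=T_1\times T_2$ and $\kappa$ is surjective on the tangent space of $T_1$, then the relative Hilbert scheme is smooth over $T_2$ at $C$, and the same surjectivity holds at nearby points.
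\end{lemma}

Now let $\Sigma\subset\PP^3$ be a smooth quintic surface, so that $K_\Sigma=H$ and $\chi(\O_\Sigma)=5$. A divisor $D$ of type $(d,g)$ satisfies
\begin{equation}\label{rr}
\chi(\O_\Sigma(D))=g-d+4,\qquad \Delta(d,g)=(D.H)^2-D^2H^2 .
\end{equation}
If $D$ is effective, then $H^1(\O_\Sigma(kH-D))=H^1(\I_{D/\PP^3}(k))$.

If $D$ is smooth, then $\N_{D/\Sigma}=\omega_D(-1)$, and the sequence
\[ 0\to\N_{D/\Sigma}\to\N_{D/\PP^3}\to\O_D(5)\to0 \]
gives the obstruction map
\[ \partial_D:V_5\to H^1(\N_{D/\Sigma})=H^0(\O_D(1))^*. \]
The extension class is a linear form $\theta_D$ on $H^0(\O_D(6))$, and $\langle\partial_Du,a\rangle=\theta_D(ua)$.

The map $H^1(\N_{D/\Sigma})\to H^2(\O_\Sigma)$ has kernel $H^1(\O_\Sigma(D))$ and is dual to the restriction $V_1\to H^0(\O_D(1))$. Its composite with $\partial_D$ is the obstruction $o_D:V_5\to H^2(\O_\Sigma)$ to deforming the line bundle $\O_\Sigma(D)$. The latter is defined for every divisor class, is additive in the class, and vanishes for $H$.

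We call a smooth curve $C\subset\Sigma$ \emph{good} if $H^1(\O_\Sigma(C))=0$ and $\partial_C$ is surjective.

\begin{lemma}\label{good}
{\rm (a)} A smooth divisor $D\subset\Sigma$ of degree at least $6$ with $H^1(\O_\Sigma(D))=0$ is connected. It is good if and only if $o_D$ is surjective.

{\rm (b)} If $C$ is good of type $(d,g)$ and $d\geq6$, then a general member of $|C+H|$ is good of type $(d+5,g+d+5)$.

{\rm (c)} Let $C\subset\PP^3$ be a smooth curve with $\I_C(5)$ globally generated and
\[ H^1(\I_C(1))=H^1(\I_C(5))=H^1(\N_{C/\PP^3})=0. \]
Then $C$ is a good curve on a smooth quintic surface.
\end{lemma}

\begin{proof}
(a) The restriction of $D+H$ to a smooth plane section has degree at least $11$, so it is nonspecial. Hence $H^1(\O_\Sigma(D+H))=0$. By duality $H^1(\O_\Sigma(-D))=0$, so $D$ is connected. As $D$ is not planar, $H^1(\N_{D/\Sigma})\to H^2(\O_\Sigma)$ is an isomorphism.

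(b) We have $h^0(\O_\Sigma(C+H))\geq d+1>4$, so $C$ is not a fixed component of $|C+H|$. The base locus is therefore a finite subset of $C$, and the union of $C$ with a general plane section is smooth there. By Bertini's theorem the general member is smooth. Now apply (a), using $H^1(\O_\Sigma(C+H))=0$ and $o_{C+H}=o_C$.

(c) Since $\I_C(5)$ is globally generated, a general quintic $\Sigma$ through $C$ is smooth. The group $H^1(\O_\Sigma(C))$ is dual to $H^1(\I_C(1))$, and the other two vanishings make $\partial_C$ surjective.
\end{proof}

\begin{prop}\label{lift}
If a good curve of type $(d,g)$ exists, then a general quintic threefold has a smooth hyperplane section containing a smooth curve of type $(d,g)$.
\end{prop}

\begin{proof}
Let $C$ be good on $\Sigma=\{\varphi=0\}$. Then $W=H^0(\O_C(1))$ is a quotient of $V_1$. Surjectivity of $\partial_C$ says that $\theta_C$, viewed on $\Sym^6W$, satisfies the hypothesis of Proposition \ref{hess}. So there is a quartic $G=y^4$ such that $a\mapsto\partial_C(aG)$ is surjective on $V_1$.

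Consider the surfaces $\Phi(x_0,\dots,x_3,a)=0$, parametrized by $a\in V_1$ and by the quintics $\Phi$ in five variables. At $a=0$, $\Phi=\varphi+x_4G$, the obstruction map in the directions of $V_1$ is $a\mapsto\partial_C(aG)$. By Lemma \ref{hilb}, the pair $C\subset\Sigma$ deforms to a hyperplane section of every nearby quintic threefold.
\end{proof}

\section{The restrictions on $(d,g)$ and the case $\Delta<30$}\label{small}

\begin{prop}\label{deg}
An integral curve on a normal quintic surface $\Sigma\subset\PP^3$ has $\Delta\in\{0,16,24\}$ or $\Delta\geq30$.
\end{prop}

\begin{proof}
For a Weil divisor $D$ the sheaf $\O_\Sigma(D)$ is Cohen-Macaulay, so $H^i(\O_\Sigma(D))$ is dual to $H^{2-i}(\O_\Sigma(H-D))$. Put $p(D)=\chi(\O_\Sigma(-D))-4$. If $D>0$, this is the arithmetic genus of the locally Cohen-Macaulay curve $D$. Duality and restriction to a smooth plane section give
\[ p(D+H)=p(D)+\deg D+5,\qquad p(-D)=p(D)-\deg D. \]
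Hence $\Delta(\deg D,p(D))$ is unchanged by $D\mapsto\pm D+kH$. Starting from the given curve, we obtain a divisor $D$ of degree $e\in\{3,4,5\}$ with the same $\Delta$.

Suppose $\Delta<30$. Then $p(D)\geq1,2,4$ for $e=3,4,5$ respectively, so $\chi(\O_\Sigma(D))=p(D)-e+4>0$. Thus $D$ or $H-D$ is linearly equivalent to an effective divisor.

In the first case that divisor is planar by Proposition \ref{space}(a), and $\Delta=24,16,0$ respectively. In the second case it is zero, a line, or a curve of degree $2$ and genus $p\leq0$. Then $\Delta$ is $0$, $16$ or $24-10p$, and $\Delta<30$ forces $p=0$.
\end{proof}

For nondegenerate curves, \cite{LR} gives $\Delta\geq 2d-12$. We need a bound that is also useful in low degree.

\begin{prop}\label{nondeg}
A smooth curve $C$ that spans $\PP^4$ and lies on a smooth quintic threefold $X$ has $\Delta\geq34$.
\end{prop}

\begin{proof}
A very general hyperplane section $\Sigma$ of $X$ has $\Pic\Sigma=\ZZ H$, by the Noether-Lefschetz theorem for hyperplane sections \cite[\S3.3]{Vo2}. The set $Z=C\cap\Sigma$ consists of $d$ points in linear general position in $\PP^3$. Let $h_Z$ be its Hilbert function. Castelnuovo's method \cite[III.2]{ACGH} gives
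\[ g\leq\sum_{k\geq1}(d-h_Z(k)),\qquad h_Z(k)\geq\min(d,3k+1). \]

We claim that $h_Z(k)\geq\min(d,10k-31)$ for $k\geq5$, and prove it by Reider's method \cite{La}. If not, there is a minimal subset $Z'\subset Z$ imposing dependent conditions in degree $k$, with $|Z'|<10(k-3)$. It has more than three points, so it is not planar. By minimality it has the Cayley-Bacharach property for $|K_\Sigma+(k-1)H|$. Hence there is a locally free extension
\[ 0\to\O_\Sigma\to E\to\I_{Z'}(k-1)\to0 . \]
We have $4c_2(E)<40(k-3)\leq5(k-1)^2=c_1(E)^2$. By Bogomolov's theorem there is an exact sequence
\[ 0\to\O_\Sigma(b)\to E\to\I_{Z''}(a)\to0 \]
with $Z''$ finite, $a+b=k-1$ and $a<b$. As $b>0$, the map $\O_\Sigma(b)\to\I_{Z'}(k-1)$ is nonzero. So $Z'$ lies on a member of $|aH|$, and $a\geq2$. Then $|Z'|=c_2(E)\geq5ab\geq10(k-3)$, a contradiction.

Let $r_k=3k+1$ for $k\leq4$ and $r_k=10k-31$ for $k\geq5$. Let $n\geq1$ be the largest index with $r_n\leq d$, and put $s_n=r_1+\dots+r_n$. Then $g\leq nd-s_n$, so
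\[ \Delta\geq d^2-(10n-5)d+10+10s_n\geq 10+10s_n-\tfrac14(10n-5)^2 . \]
For $n=1,2,3,4$ we have $s_n=4,11,21,34$, and the right side exceeds $43$. For $n\geq5$ we have $s_n=5n^2-26n+58$, and the right side is $25n^2-235n+583.75\geq33.75$.
\end{proof}

\begin{cor}\label{nec}
The type of a smooth curve on a smooth quintic threefold satisfies (i) or (ii) of Theorem \ref{main}.
\end{cor}

\begin{proof}
Hyperplane sections of a smooth hypersurface have isolated singularities, so here they are normal. The two propositions give the restriction on $\Delta$.

The five excluded pairs have $\Delta\leq30$, so a curve of such a type would lie in a hyperplane. None is the type of a plane curve, and all satisfy $g>d(d-3)/6+1$. None has the form required by Proposition \ref{space}(b).
\end{proof}

\begin{prop}\label{special}
Every pair in case (i) of Theorem \ref{main} occurs on a smooth hyperplane section of a general quintic threefold $X$.
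\end{prop}

\begin{proof}
The values $\Delta=0,16,24$ correspond to $d\equiv0,\pm1,\pm2\pmod5$, and in each case $d$ determines $g$. Complete intersections give $\Delta=0$.

By Lemma \ref{good}(c) and Proposition \ref{lift}, $X$ has smooth hyperplane sections containing a line, a smooth conic and a smooth plane cubic respectively. This settles $d=1,2,3$. The first of these sections also contains a plane quartic, residual to the line.

Let $D\subset\Sigma$ be one of these plane curves, of degree $r\leq4$. It has $\Delta=16$ or $24$. For $k\geq r$ the system $|kH-D|$ is base point free. Its general member is smooth and has the same $\Delta$ by \eqref{rr}. It is connected, because $H^1(\O_\Sigma(D-kH))$ is dual to $H^1(\I_{D/\PP^3}(k+1))=0$. The degrees $5k-r$ so obtained are all $d\geq4$ prime to $5$ except $6$, $7$ and $11$.
\end{proof}

\section{Plane sections of quartic surfaces}\label{quartic}

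Let $B$ be a smooth curve of type $(e,h)$ on a smooth quartic $S=\{f=0\}$, and let
\[ \delta:H^0(\O_B(4))\to H^1(\N_{B/S})=H^1(\omega_B)=\CC \]
be the connecting map. We also regard $\delta$ as a form on $V_4$. There it is the obstruction to deforming $\O_S(B)$, so by the local Torelli theorem it is nonzero when $B$ is not proportional to $H$.

Assume $e^2-8h>4$. The pairs $(f,B)$ then form a smooth variety. Let $\mathcal B$ be the connected component containing a pair given by Theorem \ref{mori}. It is invariant under $GL_4$. The Picard lattice of that pair has discriminant $e^2-8h+8>12$ in absolute value, while $H$ and a line or a conic span a lattice of discriminant $9$ or $12$. So a general surface of $\mathcal B$ contains no line or conic, and all its plane sections are integral.

\begin{lemma}\label{rank}
For general $(f,B)\in\mathcal B$ we have $\delta(xV_3)\neq0$ for every nonzero $x\in V_1$.
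\end{lemma}

\begin{proof}
The closure $\mathcal W$ of the image of $\mathcal B$ in $V_4$ is an irreducible cone of codimension one, with tangent space $\ker\delta$ at a general point. By specialization, every smooth surface in $\mathcal W$ has Picard number at least $2$.

Suppose the lemma fails. A general $\delta$ in the dual cone $\mathcal W^*$ then satisfies $\delta(xV_3)=0$ for some $x\neq0$, which can locally be chosen holomorphic in $\delta$. Differentiating $\delta(x^2q)=0$ along $\mathcal W^*$, for fixed $q\in V_2$, gives
\[ \dot\delta(x^2q)=-2\delta(x\dot xq)=0. \]
By biduality, the annihilator of the tangent space of $\mathcal W^*$ at $\delta$ contains $f$ and lies in $\mathcal W$. Hence $f+x^2V_2\subset\mathcal W$.

Take a general $y\in V_1$ and consider the pencil $f+x^3y+tx^4=0$, $t\in\CC$. Its members are smooth along the integral base curve $\Gamma=\{x=f=0\}$. On the affine space $x=1$, the function $f+y$ has nondegenerate critical points by Sard's theorem. Its critical values are distinct, since they have different derivatives with respect to $y$. So each singular member has a single node.

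The Picard lattice of a very general member is preserved by monodromy. Suppose a class $\lambda$ in it had $\lambda.v\neq0$ for a vanishing cycle $v$. By the Picard-Lefschetz formula $v$ would be algebraic. Since $v^2=-2$, either $v$ or $-v$ would be effective, contradicting $v.H=0$. As the affine line is simply connected, the monodromy on the Picard lattice is therefore trivial. So the Picard group of the generic fibre over $\CC(t)$ has rank at least $2$.

On the other hand, the complement of $\Gamma$ in the generic fibre is the spectrum of a localization of a polynomial ring in three variables. Its Picard group is trivial, so that of the generic fibre is generated by $\Gamma$. This is a contradiction.
\end{proof}

Let $\mathcal B^\circ\subset\mathcal B$ be the dense open set where Lemma \ref{rank} holds and $\Gamma=S\cap P$ is smooth and transversal to $B$. Let $\mathcal P_e$ be the irreducible variety of pairs $(\gamma,\eta)$, where $\gamma$ is the equation of a smooth quartic in $P$ and $\eta$ is a line bundle of degree $e$ on it.

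The first order deformations of $f$ that fix $f|_P$ are $f+\epsilon x_3u$, with $u\in V_3$. The curve $B$ follows if and only if $\delta(x_3u)=0$. It then moves by a section $\nu$ of $\N_{B/\PP^3}$ with $df(\nu)=-x_3u$. At a point $z\in B\cap P$ we have $\nu(z)\in\N_{B/S}|_z=T_z\Gamma$. This is the \emph{displacement} of $z$ along $\Gamma$.

\begin{prop}\label{dom}
Under such a deformation, the derivative of $\O_\Gamma(B)$ is, up to a fixed nonzero factor, the linear form
\[ a\mapsto\delta(au)\quad\text{on}\quad H^0(\omega_\Gamma)=V_1/\CC x_3 . \]
The map $\mathcal B^\circ\to\mathcal P_e$, $(f,B)\mapsto(f|_P,\O_\Gamma(B))$, is smooth. In particular its image is open and dense.
\end{prop}

\begin{proof}
Let $\Omega$ be the holomorphic $2$-form on $S$, which identifies $\N_{B/S}$ with $\omega_B$. The rational section $-a\nu/x_3$ of $\N_{B/\PP^3}$ lifts $au$, and its polar parts lie in $\omega_B$. So $\delta(au)$ is, up to sign, the sum of their residues. Up to sign, the residue at $z$ is the value on $\nu(z)$ of the form $\operatorname{Res}_\Gamma(a\Omega/x_3)\in H^0(\omega_\Gamma)$. The sum of these values is the derivative of the Abel-Jacobi map.

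By Lemma \ref{rank}, the map $V_3\to V_1^*$, $u\mapsto\delta(\,\cdot\,u)$, is surjective. So $\O_\Gamma(B)$ moves in every direction while $f|_P$ stays fixed. Since $\delta(x_3V_3)\neq0$, every first order deformation of $f|_P$ also lifts to $\mathcal B$.
\end{proof}

\begin{cor}\label{rat}
Let $r\geq2$. In the variety of triples $(\gamma,z_1,z_2)$, with $z_1,z_2$ distinct points of a smooth plane quartic $\Gamma=\{\gamma=0\}$, there is a dense open set $U_r$ with the following property. For every triple in $U_r$ and every finite set $Z\subset\Gamma\setminus\{z_1,z_2\}$, there is a smooth quartic surface $\{f=0\}$ with $f|_P=\gamma$ containing a smooth rational curve $R$ of degree $r$ such that:
\begin{itemize}
\item[(a)] $R$ is transversal to $P$, contains $z_1,z_2$ and avoids $Z$;
\item[(b)] $\delta(x_3^4)\neq0$;
\item[(c)] the map $u\mapsto(\nu(z_1),\nu(z_2))$ from $\{u\in V_3:\delta(x_3u)=0\}$ to $T_{z_1}\Gamma\oplus T_{z_2}\Gamma$ is surjective.
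\end{itemize}
\end{cor}

\begin{proof}
Since $\delta\neq0$ and fourth powers span $V_4$, invariance under $GL_4$ shows that (b) holds for general $(f,R)$.

Let $r\geq3$. Proposition \ref{dom} applies with $(e,h)=(r,0)$. As $\Pic\Gamma$ has dimension $3$, some three points of $R\cap P$ have independent displacements. Fix $(f,R)$ and vary the plane. Transversal planes with an ordered triple of intersection points form an irreducible variety, by the uniform position principle \cite[III.1]{ACGH}. So for general $(f,R)$, \emph{any} three points of $R\cap P$ have independent displacements.

On this open set, the map $(f,R,z_1,z_2)\mapsto(f|_P,z_1,z_2)$ is smooth and (c) holds. Let $U_r$ be its image. Along a fibre every other point of $R\cap P$ moves, so a general member of the fibre avoids $Z$.

For $r=2$ there are no other points. The quadruples $(f,R,z_1,z_2)$ form an irreducible variety whose general member has a smooth surface. It dominates the variety of triples, since a plane quartic through $R\cap P$ extends to a quartic surface through the conic $R$. Generic smoothness gives $U_2$ and (c).
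\end{proof}

\section{The case $\Delta\geq30$ and $g\geq d-2$}\label{high}

As in \cite{GP}, the plane curves we need come from sums of squares.

\begin{lemma}\label{exc}
For every $n\geq1$, the blow-up of $\PP^2$ at nine general points contains a $(-1)$-curve of degree $n$.
\end{lemma}

\begin{proof}
For nine very general points, every class $M$ with $M^2=M.K=-1$ is the class of a smooth rational curve \cite{Na}. For a fixed class this is an open condition. So we need integers $\mu_1,\dots,\mu_9$ with $\sum\mu_i=3n-1$ and $\sum\mu_i^2=n^2+1$.

For $n=1$ take the line through two points. Otherwise write $n=3k+j$ with $k\geq1$ and $j\in\{-1,0,1\}$, and put $\mu_i=k+a_i$. The conditions become
\[ \sum a_i=3j-1,\qquad \sum a_i^2=2k+j^2+1 . \]
For $j=0,1$, write $k-j=b_1^2+\dots+b_4^2$, and take for the $a_i$ the numbers $3j-1,\pm b_1,\dots,\pm b_4$. For $j=-1$, Gauss's theorem on triangular numbers gives $k-1=w^2+\sum_{i=1}^3b_i(b_i+1)$ with $w\in\{0,1\}$. Take the numbers $-1$, $\pm w$, and $b_i,-1-b_i$ for $i=1,2,3$.
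\end{proof}

\begin{prop}\label{glue}
Let $d\geq8$. Put $e=d-4$ if $d\leq12$, and $e=\lfloor d/2\rfloor+2$ if $d\geq13$. Let $h\geq0$ satisfy $e^2-8h>4$. Then there is a good curve $C$ of type $(d,d-2+h)$ on a smooth quintic surface $\Sigma$, with $h^0(\O_\Sigma(C))=h+2$.

Given a dense open set $\mathcal U\subset\mathcal P_e$, we can also arrange that:
\begin{itemize}
\item[(a)] $\Sigma\cap P$ is the union of a line $L$ and a smooth quartic $\Gamma'=\{\gamma'=0\}$, and $(\gamma',\O_{\Gamma'}(C))\in\mathcal U$;
\item[(b)] $\partial_C$ is surjective on $x_3V_4$.
\end{itemize}
\end{prop}

\begin{proof}
\emph{Step 1: a curve on a quartic.} If $d\leq12$, put $n=0$ and $m=20-d$. If $d\geq13$, write $d=2n+21-m$ with $m\in\{9,10\}$ and $n\geq1$. In both cases $8\leq m\leq12$ and $d=n+4+e$.

Choose general points $p_1,\dots,p_m\in P$ and a general quartic $\Gamma=\{\gamma=0\}$ through them. If $n\geq1$, let $M$ be the curve of Lemma \ref{exc} for $p_1,\dots,p_9$. If $n=0$, let $M=0$. Let $\mu_i\geq0$ be the multiplicity at $p_i$ of the plane image of $M$. The line bundle
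\begin{equation}\label{eta}
\eta=\O_\Gamma\Big((n+4)H-\sum_{i\leq m}(\mu_i+1)p_i\Big)
\end{equation}
has degree $e$. The pointed quartic $(\Gamma;p_i)$ is general, so $(\gamma,\eta)$ is general in $\mathcal P_e$. By Proposition \ref{dom} there is $(f,B)\in\mathcal B^\circ$, with $B$ of type $(e,h)$, such that $f|_P=\gamma$ and $\O_\Gamma(B)=\eta$. Put $S=\{f=0\}$.

If $M\neq0$, we may assume that the divisor cut by $M$ on the strict transform of $\Gamma$ is not a subdivisor of $B\cap\Gamma$. To see this, keep $\Gamma$ and $B$ fixed and move the $p_i$ along $\Gamma$ without changing $\eta$. Let $v_i\in H^0(\omega_\Gamma)^*\cong\CC^3$ represent $p_i$. The possible velocities $c_i$ are the solutions of $\sum(\mu_i+1)c_iv_i=0$, and the class cut by $M$ has derivative $-\sum\mu_ic_iv_i=\sum c_iv_i$. If this always vanished, some endomorphism of $\CC^3$ would send each $(\mu_i+1)v_i$ to $v_i$. The points being general, it would be scalar, so all $\mu_i$ would be equal. This contradicts $\mu_1+\dots+\mu_9=3n-1$. So a small motion of the points achieves our aim.

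\emph{Step 2: a curve on a blown-up plane.} Choose a general quartic $\Gamma'=\{\gamma'=0\}$ through $p_1,\dots,p_m$ and a general line $L=\{\ell=0\}$, and put $F=\ell\gamma'$. Formula \eqref{eta} also defines a line bundle $\eta'$ on $\Gamma'$, and $(\gamma',\eta')\in\mathcal U$ by generality.

On $\Gamma$, the class $4H-\sum_{i\leq m}p_i$ is general of degree at least $4$, hence base point free. So $F$ cuts $\Gamma$ in $20$ distinct points $p_1,\dots,p_{20}$, and those with $i>m$ lie neither on $B$ nor on $M$. Let $\tilde P$ be the blow-up of $P$ at these $20$ points, with exceptional curves $E_i$, and identify $\Gamma$ with its strict transform. The divisor
\[ M'=M+\sum_{i>m}E_i \]
is a disjoint union of $(-1)$-curves. Thus $\O_{\tilde P}(M')$ has $h^0=1$ and no higher cohomology.

The class $\Gamma+M'$ restricts to $\eta$ on $\Gamma$ and to $\eta'$ on the strict transform of $\Gamma'$. Since $H^1(\O_{\tilde P}(M'))=0$, some $A_0\in|\Gamma+M'|$ cuts the divisor $B\cap\Gamma$ on $\Gamma$. By our choices, $A_0$ contains no component of $M'$. So the pencil spanned by $A_0$ and $\Gamma+M'$ has finite base locus. At base points on $\Gamma$ the member $A_0$ is smooth, because $B\cap\Gamma$ is reduced. At the other base points the member $\Gamma+M'$ is smooth. A general member $A$ is therefore a smooth divisor with $A\cap\Gamma=B\cap\Gamma$.

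\emph{Step 3: smoothing.} Consider the $\PP^1$-bundle over $\PP^3$ with fibre coordinates $\alpha,\beta$ of weights $1,0$. For $(u,t)$ near $0$ in $V_3\times\CC$, the equations
\[ x_3\beta=t\alpha,\qquad \alpha(f+x_3u)+\beta F=0 \]
define a flat family of surfaces $Y_{u,t}$. For $t\neq0$, this is the quintic
\[ x_3(f+x_3u)+tF=0. \]
For $t=0$, it is the union of $\tilde P$ and the quartic $f+x_3u=0$, glued along $\Gamma$.

Near a point of $\Gamma$ put $\alpha=1$. The second equation defines a smooth threefold with local coordinates $x_3,\beta,w$, in which the surface is $x_3\beta=t$. So the nearby fibres with $t\neq0$ are smooth. The curve $C_*=A\cup B$ is a Cartier divisor on $Y=Y_{0,0}$, given near a node by an equation $w=a(\beta)+b(x_3)$. Hence any small deformation of it to a fibre with $t\neq0$ is smooth.

Consider the sequences
\begin{gather*}
0\to\O_{\tilde P}(-\Gamma)\to\O_Y\to\O_S\to0,\\
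0\to\O_{\tilde P}(M')\to\O_Y(C_*)\to\O_S(B)\to0 .
\end{gather*}
They show that $h^2(\O_Y)=4$, and that $\O_Y(C_*)$ has $h^0=h+2$ and no higher cohomology. Therefore $h^1(\N_{C_*/Y})=4$.

Let $\kappa:V_3\to H^1(\N_{C_*/Y})$ be the obstruction map for the parameter $u$. If $\kappa(u)=0$, then $C_*$ lifts to first order. In particular $B$ lifts, so $\delta(x_3u)=0$. The pair $(\tilde P,\Gamma)$ does not depend on $u$ and $H^1(\O_{\tilde P})=0$, so the class of $A\cap\Gamma=B\cap\Gamma$ stays constant. Proposition \ref{dom} now gives $\delta(uV_1)=0$. By Lemma \ref{rank} these are four independent conditions on $u$. Hence $\kappa$ is surjective.

By Lemma \ref{hilb}, $C_*$ deforms to a smooth divisor $C$ on a smooth quintic $\Sigma=Y_{u,t}$, and $\partial_C$ is surjective on $x_3^2V_3$. This gives (b). The degree of $C$ is $n+4+e=d$. By semicontinuity, $\O_\Sigma(C)$ has $h^0=h+2$ and no higher cohomology. So $C$ is connected by Lemma \ref{good}(a), hence good, and its genus is $d-2+h$ by \eqref{rr}.

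Finally, $\Sigma\cap P=L\cup\Gamma'$. The curve $x_3=\alpha=\gamma'=0$ lies in every $Y_{u,t}$, and in $Y$ it is the strict transform of $\Gamma'$. So $\O_{\Gamma'}(C)$ is close to $\eta'$, which gives (a).
\end{proof}

\begin{thm}\label{highthm}
Let $g\geq d-2$ and $\Delta\geq30$, with $(d,g)\neq(5,3),(10,13)$. Then there is a good curve of type $(d,g)$.
\end{thm}

\begin{proof}
The hypotheses force $d\geq6$. For $d\leq10$, Proposition \ref{glue} covers all pairs except
\[ (6,4),\ (7,6),\ (8,8),\ (7,5),\ (9,10),\ (10,12). \]
For the first three, take smooth curves of bidegree $(3,3)$, $(3,4)$, $(3,5)$ on a smooth quadric. For the last three, take general members of $|3H-Q|$, $|3H|$, $|4H-Q|$ on a smooth cubic surface, where $Q$ is a conic.

In each case $|5H-C|$ is base point free on the surface, so $\I_C(5)$ is globally generated. The groups $H^1(\I_C(1))$ and $H^1(\I_C(5))$ vanish: on the quadric by the K\"unneth formula, and on the cubic because the curves are arithmetically Cohen-Macaulay. If $s$ is the degree of the surface, $\N_{C/\PP^3}$ is an extension of $\O_C(s)$ by $\omega_C(4-s)$, and both are nonspecial by degree. So Lemma \ref{good}(c) applies.

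Next we treat $(15,28)$. Let $\Sigma$ be a smooth quintic containing skew lines $L_1,L_2$. Their union spans $\PP^3$ and has $H^1(\N)=H^1(\I(5))=0$ in $\PP^3$, so $o_{L_1}+o_{L_2}$ is surjective. Each $o_{L_i}$ factors through restriction to $L_i$, and the restrictions of a quintic to the two lines can be prescribed independently. So $o_{L_1}-o_{L_2}$ is surjective too.

Let $D$ be the union of $L_2$ and a general plane quartic in $|H-L_1|$. These meet in one point. In suitable coordinates $D$ has ideal $(x_0x_3,x_1x_3,q)$, with $q\in(x_0,x_1)$ a quartic. This is the ideal of maximal minors of a $2\times3$ matrix, so $D$ is arithmetically Cohen-Macaulay. Thus $4H-D\sim3H+L_1-L_2$ is base point free and has $H^1=0$. Its general member has degree $15$ and $\Delta=30$, and is good by Lemma \ref{good}(a).

Now let $d\geq11$ and argue by induction. If $g\leq2d-8$, put $h=g-d+2$ and let $e$ be as in Proposition \ref{glue}. Then $d\leq2e-3$ and $h\leq d-6\leq2e-9$, so
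\[ e^2-8h\geq(e-8)^2+8>4, \]
and that proposition applies.

If $g\geq2d-7$, put $(d',g')=(d-5,g-d)$. This pair has the same $\Delta$ and satisfies $d'\geq6$ and $g'\geq d'-2$. If it is $(10,13)$, then $(d,g)=(15,28)$. Otherwise we conclude by induction and Lemma \ref{good}(b).
\end{proof}

Together with Propositions \ref{lift} and \ref{special}, this proves the existence statement of Theorem \ref{main} for $g\geq d-2$.

\section{The case $g\leq d-3$}\label{low}

\begin{thm}\label{lowthm}
If $0\leq g\leq d-3$, then a general quintic threefold $X$ contains a smooth curve $C$ of type $(d,g)$ with $H^0(\N_{C/X})=0$.
\end{thm}

\begin{proof}
For $g\leq6$ this statement is contained in \cite[Thm.~1.2(a)]{Kn2}. Let $g\geq7$ and put $r=d-g-1\geq2$. We attach a rational curve of degree $r$ at two points to a curve of type $(g+1,g-1)$.

\emph{Step 1: the two curves.} We use Proposition \ref{glue} in degree $g+1$ with $h=0$. For general $\gamma$, the pairs $(z_1,z_2)$ with $(\gamma,z_1,z_2)\notin U_r$ lie on a curve in $\Gamma\times\Gamma$. Consider the effective divisors of degree $e$ whose support contains no pair from $U_r$. Apart from finitely many of them, such a divisor has a point that determines all its other points up to finitely many choices. So these divisors form a family of dimension at most $1$, and a general line bundle of degree $e$ has none in its linear system. Choose $\mathcal U\subset\mathcal P_e$ to consist of such line bundles.

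We obtain a good curve $C_0$ of type $(g+1,g-1)$ on a smooth surface
\[ \Sigma=\{\ell\gamma+x_3\psi=0\},\qquad \Sigma\cap P=L\cup\Gamma, \]
where we have dropped the primes. There are points $z_1,z_2\in C_0\cap\Gamma$ with $(\gamma,z_1,z_2)\in U_r$, and $\partial_{C_0}$ is surjective on $x_3V_4$. Since $h^0(\O_\Sigma(C_0))=2$, the space $H^0(\N_{C_0/\Sigma})$ is spanned by one section $\tau$.

These conditions persist when $P$ moves slightly in the pencil of planes through $L$ and the coordinates are changed accordingly. The pencil $|H-L|$ is base point free. So we may assume that $\Gamma$ meets $C_0$ transversally, away from $L$ and from the zeros of $\tau$.

View $\Sigma$ in the hyperplane $x_4=0$ of $\PP^4$. Apply Corollary \ref{rat} in the hyperplane $\Pi=\{x_3=0\}$, with $x_4$ in the role of $x_3$. We get a smooth quartic $S=\{f=0\}\subset\Pi$ with $f|_P=\gamma$, and a smooth rational curve $R\subset S$ of degree $r$ with
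\[ R\cap C_0=\{z_1,z_2\},\qquad R\cap L=\emptyset,\qquad \delta(x_4^4)\neq0 . \]
As $R$ is transversal to $x_4=0$, the union $C=C_0\cup R$ is a nodal curve of type $(d,g)$.

\emph{Step 2: the threefold.} Add a general multiple of $x_4$ to $\ell$. For a cubic $c$ in $x_0,\dots,x_4$, define
\[ X_c=\{\Phi=0\},\qquad \Phi=\ell f+x_3\psi+x_3x_4c . \]
This quintic contains $\Sigma$ and $S$. Put
\[ G=\frac{\partial\Phi}{\partial x_4}\Big|_{x_4=0}=G_0+x_3c|_{x_4=0},\qquad G'=(\psi+x_4c)|_{x_3=0}, \]
where $G_0$ does not depend on $c$. We restrict $c$ to the affine hyperplane $\mathcal H$ defined by $\delta(G')=0$. Any cubic can be moved into $\mathcal H$ by adding a multiple of $x_4^3$, so $c|_{x_4=0}$ remains arbitrary. We claim that for general $c\in\mathcal H$ the threefold $X=X_c$ has the following properties.

(1) \emph{$X$ is smooth along $C$.} It is smooth along the smooth Cartier divisor $\Sigma$. On $R$ we have $d\Phi=\ell\,df+G'dx_3$, so we need $G'(y)\neq0$ at the points $y\in R$ where $\ell(y)=0$. Since $R\cap L=\emptyset$, the general choice of $\ell$ puts these points outside any given finite subset of $R$. If $x_4(y)\neq0$, the function $c\mapsto G'(y)$ is constant on $\mathcal H$ only when evaluation at $y$ is proportional to $c\mapsto\delta(x_4c)$. This happens for at most one $y$, which proves (1).

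(2) \emph{$H^0(\N_{C_0/X})=\CC\tau$.} The connecting map of
\[ 0\to\N_{C_0/\Sigma}\to\N_{C_0/X}\to\O_{C_0}(1)\to0 \]
is, up to sign, the bilinear form $\theta_{C_0}(Gaa')$ on $V_1=H^0(\O_{C_0}(1))$. Since $\partial_{C_0}$ is surjective on $x_3V_4$, Proposition \ref{hess} applies to the form $u\mapsto\theta_{C_0}(x_3u)$ on $V_5$. So $\theta_{C_0}(x_3y^3aa')$ is nondegenerate for general $y\in V_1$. The determinant of the connecting map is therefore a polynomial in $c|_{x_4=0}$ with nonzero part of degree $4$. This proves (2).

(3) \emph{$H^0(\N_{R/X})$ is spanned by one section $\sigma$.} Write $\N_{R/\PP^4}=\N_{R/\Pi}\oplus\O_R(1)$. A section $(\nu,a)$ is tangent to $X$ when $\ell\,df(\nu)+G'a=0$. As $\ell$ and $G'$ have no common zero on $R$, this means that $(df(\nu),a)$ is a constant multiple of $(-G',\ell)$. The equation $df(\nu)=-G'$ has a solution because $\delta(G')=0$. It is unique because $\N_{R/S}$ has degree $-2$.

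Put $W_i=T_{z_i}X/(T_{z_i}C_0+T_{z_i}R)$. This line does not depend on $c$ and is identified with $T_{z_i}\Gamma$. Let $\tau_i,\sigma_i\in W_i$ be the values of $\tau,\sigma$. By Step 1, $\tau_1$ and $\tau_2$ are nonzero.

(4) \emph{The vectors $(\tau_1,\tau_2)$ and $(\sigma_1,\sigma_2)$ are independent.} Changing $c$ by $c'$ with $\delta(x_4c')=0$ changes $\sigma$ by $(\nu',0)$, where $df(\nu')=-x_4c'$. By Corollary \ref{rat}(c), the pair $(\sigma_1,\sigma_2)$ takes every value as $c$ runs through $\mathcal H$.

\emph{Step 3: rigidity.} Let $\xi\in H^0(\N_{C/X})$. On each component of $C$, it restricts to a rational section of the normal bundle of that component, with at most a simple pole at $z_i$ in the direction of the other component. Both polar parts are given by the image $\rho_i$ of $\xi$ in the deformation space $T_{z_i}C_0\otimes T_{z_i}R$ of the node.

The smooth locus of $X$ has a nowhere vanishing $3$-form. It makes this deformation space dual to $W_i$, and identifies the determinant of each normal bundle with the canonical bundle of the curve. So $\xi\wedge\tau$ and $\xi\wedge\sigma$ are rational $1$-forms on $C_0$ and $R$, with residues $\rho_i\tau_i$ and $-\rho_i\sigma_i$. The residue theorem gives
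\begin{equation}\label{res}
\rho_1\tau_1+\rho_2\tau_2=0,\qquad \rho_1\sigma_1+\rho_2\sigma_2=0 .
\end{equation}
By (4), $\rho_1=\rho_2=0$. By (2) and (3), $\xi$ then restricts to multiples of $\tau$ and $\sigma$, and these have the same values in $W_1\oplus W_2$. By (4) again, $\xi=0$.

Since $\chi(\N_{C/X})=0$, also $H^1(\N_{C/X})=0$. So at $C$ the relative Hilbert scheme is \'etale over the space of quintics.

\emph{Step 4: smoothing the nodes.} Deform $\Phi$ to $\Phi+\epsilon\ell x_4^4$. The curve follows, with derivative $\xi\in H^0(\N_{C/\PP^4})$ satisfying $d\Phi(\xi)=-\ell x_4^4$. Let $\rho_i$ again be its image in the deformation space of the node $z_i$.

As $x_4$ vanishes on $C_0$, the restriction of $\xi$ to $C_0$ is tangent to $X$. So the first equation in \eqref{res} still holds, and $\rho_1,\rho_2$ are both zero or both nonzero.

If both were zero, $\xi|_R$ would be a regular section $(\nu,a)$ of $\N_{R/\PP^4}$ with
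\[ \ell\,(df(\nu)+x_4^4)+G'a=0 . \]
As in (3), $df(\nu)+x_4^4$ would be a constant multiple of $G'$. But $\delta$ kills $df(\nu)$ and $G'$, and does not kill $x_4^4$. Hence both nodes are smoothed.

For a general quintic near $X$, the deformation of $C$ is therefore a smooth connected curve of type $(d,g)$. By semicontinuity its normal bundle has no sections.
\end{proof}

With Corollary \ref{nec}, this completes the proof of Theorem \ref{main}.

\section{Application to quintic surfaces}

The same arguments give the analogue of Mori's theorem for quintic surfaces in the range $g\geq d-2$.

\begin{thm}
Let $d>0$ and $g\geq\max(0,d-2)$. The following are equivalent:
\begin{enumerate}
\item some smooth quintic surface in $\PP^3$ contains a smooth curve of type $(d,g)$;
\item some normal quintic surface in $\PP^3$ contains such a curve;
\item the pair $(d,g)$ satisfies (i) or (ii) of Theorem \ref{main}.
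\end{enumerate}
\end{thm}

\begin{proof}
Clearly (1) implies (2), and (3) implies (1) by Theorem \ref{main}. Proposition \ref{deg} shows that (2) implies (3), since the five excluded pairs are not types of smooth curves in $\PP^3$, as seen in the proof of Corollary \ref{nec}.
\end{proof}

\medskip
\noindent\textit{Mathematics Subject Classification:} 14J32 (14H50, 14J28).

\end{document}
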